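\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\A}{\mathbb{A}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\st}{\mathrm{st}}

\title{Rational points on polarized quiver moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Batyrev--Manin conjecture, with a thin exceptional set and with the leading constant of Batyrev and Tschinkel, for all big line bundles on fine quiver moduli spaces over number fields. This includes all polarizations of all smooth quintic del Pezzo surfaces.
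\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a smooth projective variety over a number field $F$, and let $H$ be the height attached to an adelically metrized big line bundle $L$. Let $a=a(L)$ be the least real number for which $aL+K_M$ is pseudo-effective, and let $b=b(L)$ be the codimension of the smallest face of the pseudo-effective cone containing this class. For varieties close to being Fano, Batyrev and Manin \cite{BM} predict about $cB^a(\log B)^{b-1}$ rational points of height at most $B$ outside an exceptional set, which in general has to be taken thin; see \cite{LST}. According to Batyrev and Tschinkel \cite{BT}, the constant $c$ should be a convergent sum of Tamagawa constants in the sense of Peyre \cite{Pe}, taken over the fibres of the Iitaka fibration of $aL+K_M$; see also \cite[Section 2]{LS}.

Results covering all polarizations of a variety have mostly come from harmonic analysis on a group acting with a dense orbit, as for flag varieties \cite{FMT,BM}, toric varieties \cite{BTtoric} and compactifications of vector groups \cite{CLT}. Without such an action, most work concerns $L=-K_M$. For quintic del Pezzo surfaces, this case was settled for split surfaces in \cite{Bre,BD}, and for Galois general surfaces with a conic bundle over $\mathbb Q$ in \cite{HBL}. Frei and Loughran \cite{FL} treat the classes $-K_M+\alpha f$ on del Pezzo surfaces with a conic bundle of fibre class $f$, assuming $\alpha>1$ in degree at least three.

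Here we prove the conjecture for every big line bundle on every fine moduli space of modules over a hereditary algebra. This class contains the moduli spaces of stable representations of acyclic quivers in the coprime case, and it also contains non-split forms of such spaces. Their dimension and Picard rank are unbounded, and their automorphism groups can be finite.

\begin{theorem}\label{main}
Let $M$ be a fine moduli space of stable modules over a finite-dimensional hereditary $F$-algebra $($see Section~{\rm\ref{fine}}$)$. Let $L$ be an adelically metrized big line bundle on $M$, and let $\varphi$ be the Iitaka fibration of $aL+K_M$. There is a thin set $Z\subset M(F)$ such that
$$\#\{m\in M(F)\setminus Z: H(m)\leq B\}\sim\Bigl(\sum_{y\in\varphi(M(F)\setminus Z)}c_y\Bigr)B^a(\log B)^{b-1}$$
as $B\to\infty$, where $c_y>0$ is the Tamagawa constant of the fibre over $y$ $($see Section~{\rm\ref{constant}}$)$. In particular, the sum converges.
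\end{theorem}

Up to a proper closed subset, $Z$ consists of the modules having a rational submodule of a dimension vector for which a general module has finitely many, but at least two, geometric submodules. For moduli of point configurations, and thus for quintic del Pezzo surfaces, there are no such dimension vectors, and a closed exceptional set suffices.

Section~\ref{rec} collects the background on quiver moduli and defines the constants $c_y$. In Section~\ref{flags} we triangulate the dual of the effective cone by flags of submodules which a general module possesses exactly once. Such flags are closely related to the Schur sequences of Derksen and Weyman \cite{DW} and to the well-covering pairs of Ressayre \cite{Re}. In Section~\ref{fibres} we show that each maximal simplex in the face dual to $aL+K_M$ presents the fibres of $\varphi$, in codimension one, as quotients of affine spaces. Section~\ref{counting} proves Theorem~\ref{main}. There we bound the contribution of cusps in the manner of Bhargava \cite{Bh}, and we keep track of all heights at once, as proposed by Peyre \cite{Pe2}. Section~\ref{examples} contains the applications.

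\section{Recollections on quiver moduli and Tamagawa numbers}\label{rec}

\subsection{Hereditary algebras}
Up to Morita equivalence, a finite-dimensional hereditary $F$-algebra $\Lambda$ is the tensor algebra of a bimodule $\Lambda_1$ over a product $\Lambda_0=\prod_{i\in I}D_i$ of division algebras. Path algebras of acyclic quivers are the case where all $D_i$ equal $F$. For modules $W,W'$, the standard map
$$\partial_{W,W'}\colon\Hom_{\Lambda_0}(W,W')\longrightarrow\Hom_{\Lambda_0}(\Lambda_1\otimes_{\Lambda_0} W,W')$$
has kernel $\Hom(W,W')$ and cokernel $\Ext(W,W')$. Its index over $F$ is the Euler form $\langle W,W'\rangle$, a bilinear form in the dimension vectors. We write $W\perp W'$ if $\partial_{W,W'}$ is bijective.

Fix $\bd\in\mathbb N^I$, without loss of generality with positive entries, and put
$$V=\bigoplus_iD_i^{d_i},\qquad R=\Hom_{\Lambda_0}(\Lambda_1\otimes_{\Lambda_0} V,V),\qquad G_\bd=\prod_i\GL_{d_i}(D_i),\qquad G=G_\bd/\mathbb G_m.$$
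The points of $R$ are the module structures on $V$. Submodules of a rational point are defined over $F$ unless we call them geometric.

We write $\X(\cdot)$ for groups of characters over $F$. For a $\Lambda_0$-submodule $V'$, possibly geometric, let $\lambda_{V'}$ be a cocharacter with weight $1$ on $V'$ and weight $0$ on a complement. For $\chi\in\X(G_\bd)$, let $\chi(V')$ be the pairing of $\chi$ with $\lambda_{V'}$. This identifies $\X(G_\bd)_\RR$ with the dual of $\RR^I$, and $\X(G)_\RR$ with the dual of
$$\fa=\RR^I/\RR\bd.$$

\subsection{Fine moduli spaces}\label{fine}
Let $\chi\in\X(G)_{\mathbb Q}$. A point of $R$ is $\chi$-semistable if some semi-invariant of weight $k\chi$, with $k>0$, does not vanish there. By King \cite{Ki}, this holds if and only if $\chi(V')\geq0$ for all geometric submodules $V'$. Stability means strict inequality for $0\neq V'\neq V$.

We fix $\Theta\in\X(G)$ and make two assumptions:
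\begin{itemize}
\item The $\Theta$-semistable locus is non-empty and equals the stable locus $R^\st$.
\item Some $\chi\in\X(G_\bd)$ satisfies $\chi(\bd)=1$.
\end{itemize}
For a quiver, both hold if $\bd$ is $\Theta$-coprime and stable representations exist. Then $M=R^\st/G$ is smooth and projective, and $\pi\colon R^\st\to M$ is a $G$-torsor. We call $M$ a fine moduli space, and we always assume $\dim M>0$.

For a subalgebra $A\subset\End_{\Lambda_0}(V)$, the second assumption gives
\begin{equation}\label{split}
A^\times\simeq\mathbb G_m\times(A^\times/\mathbb G_m).
\end{equation}
Hence $A^\times/\mathbb G_m$ is connected and has trivial $H^1$ over every extension of $F$. A torsor under such a group is therefore surjective on rational points. By Lang's theorem and Hensel's lemma, it also induces a principal bundle on points with values in the adeles $\A$.

Each $\chi\in\X(G)$ defines a line bundle $\mathcal L_\chi$ on $M$, whose sections are the semi-invariants of weight $\chi$ on $R^\st$. In this way $\Pic(M)$ is the quotient of $\X(G)$ by the weights of the equations of the divisorial components of $R\setminus R^\st$. Let $q$ be the product of these equations and $\chi_q$ its weight. We have $\omega_M^{-1}=\mathcal L_\kappa$, where $\kappa$ is the determinant of the action on $R$.

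\subsection{Generic submodules}\label{generic}
The following constructions go back to Schofield \cite{Sc}. A flag type is a chain
$$\cF=(0=\be_0<\be_1<\dots<\be_r<\be_{r+1}=\bd)$$
of dimension vectors, and $r$ is its length. It determines a standard flag $(V_k)$ in $V$, with factors $W_k=V_k/V_{k-1}$ and diagonal cocharacters $\lambda_k=\lambda_{V_k}$. The stabilizer of this flag is a parabolic subgroup $P=G_0\ltimes U$ of $G$. The module structures preserving it form a subspace $R_\cF=R_0\oplus R_+$. Here $G_0$ and $R_0$ are the block diagonal parts, and $\sum_k\lambda_k$ has positive weights on $U$ and $R_+$.

The projective morphism
$$p_\cF\colon G\times_PR_\cF\longrightarrow R$$
has smooth irreducible source, and its fibres parametrize flags of submodules. The dimensions of source and target differ by $\sum_{k<l}\langle W_k,W_l\rangle$. At a point of $R_\cF$, the differential has the same kernel and cokernel as the map $\mathfrak g/\mathfrak p\to R/R_\cF$. The latter is block triangular with diagonal blocks $\partial_{W_k,W_l}$ for $k<l$.

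For $r=1$ we write $p_\be$. We call $\be$
\begin{itemize}
\item \emph{generic} if $p_\be$ is surjective,
\item \emph{canonical} if $p_\be$ is birational,
\item \emph{ambiguous} if $p_\be$ is surjective and generically finite of degree at least two.
\end{itemize}
For example, for the $3$-Kronecker quiver and $\bd=(2,3)$, the vector $(1,2)$ is ambiguous of degree three.

Choose a dense open $G$-stable subset $R^\flat\subset R^\st$ over which all $p_\cF$ are smooth, possibly with empty preimage. If $x\in R^\flat(F)$ has a flag of type $\cF$, then $p_\cF$ is surjective. In particular, the dimension vector $\be$ of a submodule $V'$ of $x$ is generic, and smoothness gives
\begin{equation}\label{ext}
\Ext(V',V/V')=0,\qquad\langle\be,\bd-\be\rangle=\dim_F\Hom(V',V/V')\geq0.
\end{equation}
If this number is zero, then $\be$ is canonical or ambiguous.

Let $\widetilde C\subset\RR^I$ be the cone spanned by the generic vectors, including $\bd$, and let $C$ be its image in $\fa$.

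\begin{lemma}\label{largest}
Let $x\in R^\flat(F)$, and let $\chi\in\X(G_\bd)_\RR$ be non-negative on $\widetilde C$. Then $\chi$ is non-negative on all geometric submodules of $x$. Among those on which $\chi$ vanishes there is a largest one, and it is defined over $F$.
\end{lemma}

\begin{proof}
Since $\chi(V'+V'')+\chi(V'\cap V'')=\chi(V')+\chi(V'')$, the geometric submodules minimizing $\chi$ are closed under sums. The largest of them is Galois stable, so it is defined over $F$. Its dimension vector is then generic, and the minimum is zero.
\end{proof}

Thus the dual cone $C^\vee$ is spanned by the weights of the semi-invariants on $R$, and each $x\in R^\flat(F)$ is semistable for all rational $\chi\in C^\vee$. The effective cone of $M$ is the image of $C^\vee$. It is rational polyhedral, with dual cone $C\cap\chi_q^\perp$.

\subsection{The adjoint fibration}\label{adjoint}
As $M$ is unirational, no positive multiple of $K_M$ is effective. So $a$ is a positive rational number. Write $L=\mathcal L_{\chi_L}$ and put
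$$\sigma=a\chi_L-\kappa.$$
After adding a large multiple of $\chi_q$ to $\chi_L$, which does not change $L$, the following hold.
\begin{enumerate}
\item We have $\chi_L(\be)>0$ for all generic $\be\neq0,\bd$. Indeed, such an $\be$ is non-zero in $\fa$ because $\bd$ is indivisible, and if $\chi_q(\be)=0$, then $\chi_L(\be)>0$ because $L$ is big.
\item For all positive integers $k$ with $ka\in\mathbb Z$, every section of $\mathcal L_{k\sigma}$ is a polynomial on $R$ divisible by $q$. Indeed, the section ring is a ring of invariants of a reductive group, so only finitely many generators need to be considered.
\end{enumerate}
By (2), we have $k\sigma-\chi_q\in C^\vee$ for some $k>0$. Therefore
$$\Phi=C\cap\sigma^\perp$$
is contained in $\chi_q^\perp$, and it is the face dual to the smallest face of the effective cone containing $aL+K_M$. Its linear span $\fa_\Phi$ has dimension $b\geq 1$. On $\fa_\Phi$ we have $\kappa=a\chi_L$, so $\kappa$ is positive on $\Phi\setminus\{0\}$.

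Let $\rho\colon R^\sigma\to S$ be the GIT quotient of the $\sigma$-semistable locus. Again by (2), the set $R^\sigma\setminus R^\st$ has codimension at least two, and $\rho$ induces the Iitaka fibration
$$\varphi\colon(R^\sigma\cap R^\st)/G\longrightarrow S$$
on the complement of the stable base locus of $aL+K_M$. We denote its fibres by $Y_y$.

\subsection{The expected constant}\label{constant}
We follow \cite{Pe,BT}. On a resolution of the base locus, a general $Y_y$ is the complement of the rigid adjoint divisor in the fibre. Proposition~\ref{fibre} will show the following for all $y$ occurring in Theorem~\ref{main}. The variety $Y_y$ is geometrically irreducible, and $\varphi$ is smooth along it. The Galois module $\Pic(\overline Y_y)$ is a lattice with trivial $H^1$, so no Brauer factor occurs. Finally, $\fa_\Phi$ is dual to $\Pic(Y_y)_\RR$, and $\Phi$ is dual to the effective cone of $Y_y$.

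A section of $\mathcal L_{k\sigma}$ not vanishing over $y$ gives, by adjunction, an isomorphism $\omega_{Y_y}^{-k}\simeq L^{ka}|_{Y_y}$. This defines an adelic metric on $\omega_{Y_y}^{-1}$ with height $H^a$, and thus local measures
$$\tau_v=\Bigl\|\frac{\partial}{\partial x_1}\wedge\dots\wedge\frac{\partial}{\partial x_n}\Bigr\|_v\,dx_1\cdots dx_n,\qquad n=\dim Y_y.$$
With $\Delta_F$ the discriminant of $F$, and with local Artin factors $L_v$ taken to be $1$ at the infinite places, put
$$\tau(Y_y)=|\Delta_F|^{-n/2}\lim_{s\to1}(s-1)^bL(s,\Pic\overline Y_y)\prod_vL_v(1,\Pic\overline Y_y)^{-1}\tau_v(Y_y(F_v)).$$
By the product formula, this does not depend on the chosen isomorphism. Let $dh$ be the Lebesgue measure on $\fa_\Phi$ normalized by the lattice dual to $\Pic(Y_y)$. We define
\begin{equation}\label{cy}
c_y=\frac{a^{b-1}}{(b-1)!}\,\tau(Y_y)\int_\Phi e^{-\kappa(h)}\,dh.
\end{equation}
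The factor $a^{b-1}$ accounts for passing from the anticanonical height $H^a$ to $H$. The finiteness of $\tau(Y_y)$ will be part of what we prove.

\section{Canonical flags and the effective cone}\label{flags}

We call a flag type $\cF$ canonical if $p_\cF$ is surjective and all $\be_k$ are canonical. Then $p_\cF$ is birational, and the same holds for all subchains of $\cF$. Comparing dimensions for the subchains $(\be_k)$, $(\be_l)$ and $(\be_k,\be_l)$ gives $\langle\be_k,\bd-\be_l\rangle=0$ for $k\leq l$. Taking differences, we find $\langle W_k,W_l\rangle=0$ for $k<l$. We can thus define the function
$$J=\prod_{k<l}\det\partial_{W_k,W_l}$$
on $R_0$, and $p_\cF$ is \'etale exactly where $J\neq0$. By Zariski's main theorem, $p_\cF$ is an isomorphism over an open subset $R^\cF\supset R^\flat$, with
\begin{equation}\label{chart}
R^\cF\simeq G\times_P\bigl(\{J\neq0\}\times R_+\bigr).
\end{equation}
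In particular, each $x\in R^\flat(F)$ has a unique flag of type $\cF$. It is defined over $F$, and its factors satisfy $W_k\perp W_l$ for $k<l$.

\begin{lemma}\label{characters}
Let $\cF$ be canonical, and let $(V_k)$ be the flag of this type in some $x\in R^\flat(F)$. There are $\chi_1,\dots,\chi_{r+1}\in\X(G_\bd)$ such that
$$\chi_k(V')\leq\dim_F(V_k\cap V')$$
for all submodules $V'$ of $x$, with equality if $V'$ is a member of the flag.
\end{lemma}

\begin{proof}
For $\chi_{r+1}$ we take the determinant on $V$. Let $k\leq r$ and $n=\dim_FV_k$. Sending a general module to its unique submodule of dimension vector $\be_k$ defines an equivariant rational map from $R$ to $\mathbb P(\bigwedge^n_FV)$. Write it as a polynomial map $\omega$ with coprime coordinates. Then $\omega$ is unique up to a scalar, so $g\omega(x)=\chi_k(g)\omega(gx)$ for a character $\chi_k$. Moreover, $\omega$ does not vanish where the rational map is regular.

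For a submodule $V'$, the point $\lambda_{V'}(z)x$ tends to $V'\oplus V/V'$ as $z\to0$. The vector
$$\omega(\lambda_{V'}(z)x)=z^{-\chi_k(V')}\lambda_{V'}(z)\omega(x)$$
has order $\dim_F(V_k\cap V')-\chi_k(V')$ at $z=0$, which proves the inequality. If $V'$ belongs to the flag, then the limit has a flag of type $\cF$ with the same factors as $x$. Its $k$th member is perpendicular to the corresponding quotient, so $p_{\be_k}$ is an isomorphism near the limit. Hence $\omega$ does not vanish there, and the order is zero.
\end{proof}

This leads to a triangulation of $C$.

\begin{theorem}\label{triangulation}
For a canonical flag type, the vectors $\be_1,\dots,\be_r$ are linearly independent in $\fa$. Every $h\in C$ has a unique expression $h=\sum_{k=1}^ru_k\be_k$ with a canonical flag type and real numbers $u_k>0$.
\end{theorem}

\begin{proof}
The matrix $\chi_k(\be_l)=\dim_FV_{\min(k,l)}$, for $1\leq k,l\leq r+1$, is invertible. This proves the first claim.

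Fix $x\in R^\flat(F)$. For a non-zero face $\Psi=\widetilde C\cap\chi^\perp$ of $\widetilde C$, let $V_\Psi$ be the submodule provided by Lemma~\ref{largest}. Its dimension vector $\be_\Psi$ lies in $\Psi$, and $V_\Psi$ contains every geometric submodule with dimension vector in $\Psi$. Thus $V_\Psi$ is non-zero and is the only point of $p_{\be_\Psi}^{-1}(x)$. It follows that $\be_\Psi$ is canonical, and that $V_{\Psi'}\subset V_\Psi$ for $\Psi'\subset\Psi$.

Lift $h$ to $\widetilde C$, and let $\Psi$ be the smallest face containing the lift. Subtracting the largest multiple of $\be_\Psi$ that keeps us in $\Psi$, we arrive in a proper face of $\Psi$. Iterating and reducing modulo $\bd$ gives an expression as required.

Now consider two expressions, with flags $(V_k)$ and $(V'_l)$ in $x$. Adding multiples of $\bd$, we obtain an equality
$$\sum_{k=1}^{r+1}u_k\be_k=\sum_{l=1}^{r'+1}u'_l\be'_l$$
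in $\RR^I$ with positive coefficients. Choose an $F$-basis of $V$ adapted to both flags. Define functions $\mu=\sum_ku_k1_{V_k}$ and $\mu'=\sum_lu'_l1_{V'_l}$ on this basis. Applying $\sum_ku_k\chi_k$ to the equality and using Lemma~\ref{characters}, we find
$$\mu\cdot\mu\leq\sum_{k,l}u_ku'_l\dim_F(V_k\cap V'_l)=\mu\cdot\mu'$$
for the standard scalar product. By symmetry, $\mu'\cdot\mu'\leq\mu\cdot\mu'$. Hence $\mu=\mu'$, and the two expressions agree.
\end{proof}

We call a canonical vector $\be$ \emph{neutral} if $\sigma(\be)=0$. A canonical flag type is neutral if all its members are, and we call it \emph{maximal} if it is neutral of length $b$. Since $\Phi$ is a face of $C$, we obtain the following.

\begin{corollary}\label{cover}
Neutral flag types have length at most $b$. The simplicial cones $\Phi_\cF$ spanned by the maximal ones cover $\Phi$ and have disjoint interiors.
\end{corollary}

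\section{Fibres of the adjoint fibration}\label{fibres}

We call $x\in R^\flat(F)$ \emph{ordinary} if it has no submodule of ambiguous dimension vector. Ordinary points are Zariski dense by Hilbert's irreducibility theorem. We define
$$Z=M(F)\setminus\{\pi(x): x\text{ ordinary}\}.$$
This set is thin, because each ambiguous $p_\be$ descends to an irreducible cover of $M$ of the same degree. We will shrink $R^\flat$ once more in Proposition~\ref{fibre}, and $Z$ changes accordingly.

Let $\cF$ be maximal and let $x$ be ordinary. After conjugating by $G(F)$, we can assume that $x\in R_\cF(F)$. Let $w=(W_1,\dots,W_{b+1})$ be its component in $R_0$. Denote by $\mathcal C_k$ the category of $\sigma$-semistable modules $W$ with $\sigma(W)=0$ such that
$$W_l\perp W\quad\text{for }l<k,\qquad W\perp W_l\quad\text{for }l>k.$$
As $\Lambda$ is hereditary, $\mathcal C_k$ is closed under kernels, cokernels and extensions. It contains $W_k$.

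\begin{lemma}\label{isotypic}
The module $W_k$ is a direct sum of copies of one simple object of $\mathcal C_k$. It remains semisimple in the corresponding category over $\overline F$.
\end{lemma}

\begin{proof}
Let $W'$ be a subobject of $W_k$ in $\mathcal C_k$, with preimage $V'\subset V_k$. The perpendicularity conditions give
$$\Hom(V',V/V')=\Hom(W',W_k/W'),\qquad\Ext(V',V/V')=\Ext(W',W_k/W').$$
Choose a simple subobject $N$, and first take for $W'$ the largest subobject all of whose composition factors are isomorphic to $N$. Then $\Hom(W',W_k/W')=0$. By \eqref{ext}, and since $x$ is ordinary, $V'$ has canonical dimension vector, and this vector is neutral. If $W'\neq W_k$, we obtain a neutral flag type of length $b+1$, contradicting Corollary~\ref{cover}. So all composition factors of $W_k$ are isomorphic to $N$.

Now take $W'=N$. Then \eqref{ext} gives $\Ext(N,W_k/N)=0$. If $W_k\neq N$, then $W_k/N$ surjects onto $N$, and right exactness of $\Ext$ gives $\Ext(N,N)=0$. In both cases $W_k$ is a direct sum of copies of $N$. Finally, the socle of $N\otimes\overline F$ is Galois stable, so it descends to a non-zero subobject of $N$, which must be $N$.
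\end{proof}

The stabilizer of $w$ in $G_0$ is therefore
$$G_w=\Bigl(\prod_{k=1}^{b+1}\End(W_k)^\times\Bigr)\big/\mathbb G_m,$$
where the $\End(W_k)$ are simple algebras. Thus $G_w$ is reductive, and the central cocharacters $\lambda_1,\dots,\lambda_b$ form a basis of the dual of $\X(G_w)_\RR$. We put
$$\Gamma=G_w\ltimes U,\qquad E=(w+R_+)\cap R^\st.$$
The group $\Gamma$ acts on the affine space $w+R_+$. The remarks following \eqref{split} apply to both $G_w$ and $\Gamma$.

\begin{proposition}\label{fibre}
After shrinking $R^\flat$, the following hold for all maximal $\cF$ and all ordinary $x$, with $y=\rho(x)$.
\begin{enumerate}
\item The map $\varphi$ is smooth along $Y_y$, and $Y_y$ is geometrically irreducible. The variety $E$ is a $\Gamma$-torsor over an open subset $Y_y^\cF\subset Y_y$. The complements of $Y_y^\cF$ in $Y_y$ and of $E$ in $w+R_+$ have codimension at least two.
\item We have $Y_y(F)\setminus Z\subset\pi(E(F))$, and the non-ordinary points form a thin subset of $E(F)$.
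\item The Galois module $\Pic(\overline Y_y)$ is the geometric character group of\, $\Gamma$, and it has trivial $H^1$. Restriction of line bundles identifies the dual of\, $\Pic(Y_y)_\RR$ with $\fa_\Phi$, and the dual of the effective cone of $Y_y$ with $\Phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $q'$ be an equation of the divisorial part of $R\setminus R^\cF$. It is a semi-invariant, say of weight $\chi'$. It does not vanish at the points of $R_0$ with $J\neq0$, and these are fixed by all $\lambda_k$. Hence $\chi'$ vanishes on $\be_1,\dots,\be_b$, and so on $\Phi$. It follows that $j\sigma-\chi'\in C^\vee$ for large $j$. Consequently $q'$ divides a non-zero semi-invariant $s$ whose weight is a positive multiple of $\sigma$.

The cocharacter $\sum_k\lambda_k$ contracts $R_+$ and fixes $s$. So the restriction of $s$ to $R_\cF$ depends only on the component in $R_0$, and the same is true of $\rho$. Let $R_0^\circ\subset R_0$ be the affine open set where $Js\neq0$. The complement of $R^\cF$ has codimension at least two in $R_s=\{s\neq0\}$. Using \eqref{chart} and the same contraction, we get
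$$F[R_s]^G=F[R_s\cap R^\cF]^G=F[R_0^\circ\times R_+]^P=F[R_0^\circ]^{G_0}.$$
Thus $\rho$ restricts to the affine quotient map of $R_0^\circ$ by $G_0$.

By density, some ordinary point has a component $w\in R_0^\circ$ whose orbit has maximal dimension. We claim that this orbit is closed in $R_0^\circ$. By the Hilbert--Mumford criterion, it suffices to consider a limit of $w$ in $R_0^\circ$ under a geometric cocharacter. Such a limit is the associated graded of filtrations of the $W_k$. Since $s\neq0$ at the limit, the graded pieces are $\sigma$-semistable with $\sigma=0$. Since $J\neq0$ there, the pieces of $W_k$ are perpendicular to those of $W_l$ for $k<l$. So the filtration of $W_k$ lies in $\mathcal C_k$ over $\overline F$, and it splits by Lemma~\ref{isotypic}. This proves the claim.

The union of the orbits of smaller dimension has closed image in the quotient, and this image avoids $\rho(w)$. Over its complement, each fibre of $R_0^\circ$ is a single orbit. We can therefore choose a smooth dense open subset $S^\flat\subset S$ such that, for all $y\in S^\flat$ and all maximal $\cF$:
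\begin{itemize}
\item $s$ does not vanish over $y$, and the fibre of $R_0^\circ$ over $y$ is a single orbit;
\item $\rho$ is smooth along $R_y=\rho^{-1}(y)$;
\item the complement of $R^\cF\cap R^\st$ in $R_y$ has codimension at least two.
\end{itemize}
The last condition can be met because this complement has codimension at least two in $R_s$. We replace $R^\flat$ by $R^\flat\cap\rho^{-1}(S^\flat)$. For ordinary $x$, the isomorphism \eqref{chart} now gives
$$R_y\cap R^\cF\simeq G\times_\Gamma(w+R_+),$$
and (1) follows.

The inclusion in (2) holds because $R^\flat\subset R^\cF$ and $H^1(F,\Gamma)$ is trivial. Each ambiguous $p_\be$ restricts to a finite \'etale cover of $E\cap R^\flat$. No component of this cover has degree one, since the ordinary point $x$ does not lift. So the non-ordinary points form a thin set.

By (1), line bundles on $Y_y$ correspond to $\Gamma$-equivariant line bundles on $w+R_+$, and hence to characters of $\Gamma$. This holds over $F$ and over $\overline F$. By \eqref{split}, the geometric character group is a direct summand of a permutation module, so its $H^1$ is trivial. The dual of the restriction map $\X(G)\to\X(\Gamma)$ sends the basis $(\lambda_k)$ to the basis $(\be_k)$ of $\fa_\Phi$.

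The weight of a $\Gamma$-semi-invariant polynomial on $w+R_+$ is non-negative on all $\lambda_k$. As this holds for every maximal $\cF$, effective classes on $Y_y$ are non-negative on $\Phi$ by Corollary~\ref{cover}. Conversely, a rational linear form on $\fa_\Phi$ which is non-negative on the face $\Phi$ extends to some $\chi\in C^\vee$. Since $x$ is $\chi$-semistable, a multiple of this class is effective on $Y_y$.
\end{proof}

\section{Counting rational points}\label{counting}

We put $\beta=a\log B$. Let $z$ be the idele equal to $e^{1/[F:\mathbb Q]}$ at the infinite places and to $1$ at the finite places, so that $|z|=e$. For a flag type $\cF$ and $u\in\RR^r$, we write
$$t(u)=\prod_k\lambda_k(z^{u_k})\in G(\A),\qquad h(u)=\sum_ku_k\be_k\in\fa.$$
Then $|\chi(t(u))|=e^{\chi(h(u))}$ for all $\chi\in\X(G)$.

\subsection{A uniform upper bound}
The pairs $(\cF,u)$ with $\cF$ arbitrary and $u\in\mathbb Z_{>0}^r$ parametrize the dominant cocharacters $\sum_ku_k\lambda_k$ of the diagonal maximal split torus of $G$. By reduction theory \cite{Go}, there is a compact set $\Omega_G$ such that the sets $G(F)t(u)\Omega_G$ cover $G(\A)$. Since $M(\A)$ is compact, it is the image of a compact subset of $R^\st(\A)$. Hence there is a compact $\Omega\subset R^\st(\A)$ such that the sets
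$$\mathcal M(\cF,u)=\pi\bigl(R^\st(F)\cap t(u)\Omega\bigr)$$
cover $M(F)$.

\begin{lemma}\label{box}
Uniformly in $(\cF,u)$, we have $\log H=\chi_L(h(u))+O(1)$ on $\mathcal M(\cF,u)$, and
$$\#\mathcal M(\cF,u)\ll\exp\Bigl(\kappa(h(u))-\sum_ku_k\langle\be_k,\bd-\be_k\rangle\Bigr).$$
There is a constant $T_0$ such that $V_k$ is a submodule of every $x\in R(F)\cap t(u)\Omega$ whenever $u_k>T_0$.
\end{lemma}

\begin{proof}
The metric on $L$ extends $H\circ\pi$ to a positive continuous function on $R^\st(\A)$ which transforms by $|\chi_L|$. This gives the first claim.

Write $t=t(u)$, and let $R^{(j)}$ and $\mathfrak g^{(j)}$ be the weight spaces of $\sum_ku_k\lambda_k$. A fixed compact subset of $R^{(j)}(\A)$, dilated by $z^j$, contains $O(e^{\max(j,0)\dim R^{(j)}})$ rational points. It contains no non-zero rational point if $j<-T_0$, for a suitable $T_0$. The blocks mapping $V_k$ to its complement have weight at most $-u_k$, so the last claim follows.

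Let $\Omega_U$ be a compact neighbourhood of $1$ in $U(\A)=1+\mathfrak u(\A)$. The set $U(F)\cap t\Omega_Ut^{-1}$ has $\gg\prod_{j>0}e^{j\dim\mathfrak g^{(j)}}$ elements. As $G$ acts freely on $R^\st$, each point of $\mathcal M(\cF,u)$ has at least this many rational representatives in $t\Omega_U\Omega$. Therefore
$$\#\mathcal M(\cF,u)\ll\exp\sum_{j>0}j\bigl(\dim R^{(j)}-\dim\mathfrak g^{(j)}\bigr).$$
The same sum taken over all $j$ equals $\kappa(h(u))$. Taken over $j<0$, it equals
$$\sum_{k<l}(u_k+\dots+u_{l-1})\langle W_k,W_l\rangle=\sum_ku_k\langle\be_k,\bd-\be_k\rangle.\qedhere$$
\end{proof}

We deduce that most points lie deep in the cusps attached to maximal flag types.

\begin{proposition}\label{tight}
There are $O(e^\beta\beta^{b-1})$ points in $M(F)\setminus Z$ of height at most $B$. For every $\varepsilon>0$ there is a compact set $\Omega_\varepsilon\subset R^\st(\A)$ such that, for large $B$, all but $\varepsilon e^\beta\beta^{b-1}$ of them have a representative
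$$x\in R_\cF(F)\cap t(u)\Omega_\varepsilon$$
with $\cF$ maximal and $\min_ku_k\geq2\sqrt\beta$.
\end{proposition}

\begin{proof}
Suppose that $\mathcal M(\cF,u)$ contains a point outside $Z$ of height at most $B$. Let $\mathcal K$ be the set of $k$ such that $u_k>T_0$ and $\be_k$ is neutral. By Lemma~\ref{box}, these vectors form a neutral flag type, so $|\mathcal K|\leq b$.

If $k\notin\mathcal K$ and $u_k>T_0$, then $\be_k$ is generic, but neither neutral nor ambiguous. By \eqref{ext}, we then have
$$\sigma(\be_k)+\langle\be_k,\bd-\be_k\rangle\geq\delta$$
for a constant $\delta>0$. Put $\ell=a\chi_L=\kappa+\sigma$ and $n=\sum_{k\notin\mathcal K}u_k$. Lemma~\ref{box} gives
$$\#\mathcal M(\cF,u)\ll e^{\ell(h(u))-\delta n},\qquad\ell(h(u))\leq\beta+O(1).$$

Fix $\cF$, $\mathcal K$ and the $u_k$ with $k\notin\mathcal K$. We have $\ell(\be_k)>0$ whenever $u_k>T_0$, by Section~\ref{adjoint}. If $\mathcal K\neq\emptyset$, the number of choices of the remaining $u_k$ for which $\ell(h(u))$ lies in a given unit interval is thus $O(\beta^{|\mathcal K|-1})$. Summing over them gives
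$$O\bigl(e^{-\delta n}e^\beta\beta^{|\mathcal K|-1}\bigr).$$
If $\mathcal K=\emptyset$, the contribution is $O(e^{-\delta n}\min(e^\beta,e^{O(n)}))$.

For each $n$, the number of choices of the fixed data is bounded by a polynomial in $n$. This proves the first claim, and it shows that the terms with $n>T$ contribute $O(e^{-\delta T/2}e^\beta\beta^{b-1})$. Fix $T$ large in terms of $\varepsilon$. Among the terms with $n\leq T$, those with $|\mathcal K|<b$, and those with $u_k<2\sqrt\beta$ for some $k\in\mathcal K$, contribute $o(e^\beta\beta^{b-1})$. In the remaining terms we pass to the subchain indexed by $\mathcal K$, and we absorb the other factors of $t(u)$ into the compact set.
\end{proof}

\subsection{Points in affine space}
We use two sieving results.
\begin{itemize}
\item For polynomials $q_1,q_2\in\mathbb Z[x_1,\dots,x_n]$ which are coprime over $\mathbb Q$, consider the integer points at which both are divisible by some prime $p\geq T$. The upper density of this set tends to $0$ as $T\to\infty$, where density is measured in boxes whose sides tend to infinity independently. This is Poonen's form of Ekedahl's sieve \cite[Lemma 5.1]{Po}.
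\item For a thin subset of $F^n$, there are a constant $c<1$ and infinitely many places $v$ such that its $v$-integral points occupy a proportion at most $c$ of the residue classes modulo $v$; see \cite[Section 3.6]{Se}.
\end{itemize}

\begin{lemma}\label{sieve}
Let $\mathcal V=\bigoplus_j\mathcal V_j$ be an $F$-vector space with Tamagawa measure $dx$. Let $E\subset\mathcal V$ be open with complement of codimension at least two, and let $\mathcal Z\subset \mathcal V(F)$ be thin. Let $t$ act on $\mathcal V_j(\A)$ by $z^{n_j}$. For $f\in C_c(E(\A))$, extended by zero, we have
$$|\det t|^{-1}\sum_{x\in\mathcal V(F)\setminus\mathcal Z}f(t^{-1}x)\longrightarrow\int_{E(\A)}f\,dx\qquad\text{as }\min_jn_j\to\infty.$$
\end{lemma}

\begin{proof}
By uniform approximation, we can assume that $f=\prod_vf_v$, where $f_v$ is locally constant for finite $v$ and is the characteristic function of $E(\mathcal O_v)$ for almost all $v$. For large $T$, define $f^T$ by replacing $E(\mathcal O_v)$ with $\mathcal V(\mathcal O_v)$ at the places of residue characteristic at least $T$. For $f^T$ and $\mathcal Z=\emptyset$, the claim is the convergence of Riemann sums over finitely many cosets of a lattice. Also $\int f^T\,dx\to\int f\,dx$, since $E(\mathcal O_v)$ has volume $1+O(q_v^{-2})$, where $q_v$ is the size of the residue field.

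All points contributing to these sums lie in a fixed lattice. In a $\mathbb Z$-basis adapted to the $\mathcal V_j$, they lie in a box with $O(|\det t|)$ points whose sides tend to infinity. Choose coprime polynomials vanishing on $\mathcal V\setminus E$. Their norms from $F$ to $\mathbb Q$ are coprime polynomials in the lattice coordinates, and we scale them to be integral. If $f(t^{-1}x)\neq f^T(t^{-1}x)$, both norms are divisible at $x$ by a prime $p\geq T$. The first sieving result shows that these points are negligible as $T\to\infty$. The second one, applied to arbitrarily many places, shows that $\mathcal Z$ has density zero in the boxes.
\end{proof}

\subsection{Points on one fibre}
Fix $y\in\varphi(M(F)\setminus Z)$. Extend $\omega_{Y_y}^{-1}$ to a basis of $\Pic(Y_y)_{\mathbb Q}$, and choose adelic metrics on the other members. The logarithmic heights combine to a map
$$\bh\colon Y_y(F)\longrightarrow\fa_\Phi,\qquad\kappa(\bh(m))=a\log H(m).$$

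Now fix a maximal $\cF$, with $w$, $\Gamma$ and $E$ as in Section~\ref{fibres}. Define $\deg\colon\Gamma(\A)\to\fa_\Phi$ by $\chi(\deg\gamma)=\log|\chi(\gamma)|$. Line bundles on $Y_y$ become trivial on $E$. The norms of the trivializing sections extend $\bh\circ\pi$ to a continuous map
$$\bh\colon E(\A)\longrightarrow\fa_\Phi,\qquad\bh(\gamma x)=\deg\gamma+\bh(x).$$

Let $dn$ and $dg$ be the Tamagawa measures on $U(\A)$ and $G_w(\A)$. The latter is normalized by the Artin $L$-function of the geometric character group. In the coordinates $\gamma=ng$, the product $d_r\gamma=dn\,dg$ is a right Haar measure. Its image under inversion is $d_l\gamma=|\det\Ad\gamma|^{-1}d_r\gamma$.

We write $[U]=U(F)\backslash U(\A)$, and similarly for the other groups. The quotient $[U]$ is compact of volume one. Unit groups of simple algebras have Tamagawa number one, see \cite{We,On}, and so does $G_w$ by \eqref{split}. This means that
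\begin{equation}\label{tam}
\int_{[G_w]}\phi(\deg g)\,dg=\int_{\fa_\Phi}\phi\,dh\qquad\text{for }\phi\in C_c(\fa_\Phi).
\end{equation}

Write $\det\gamma$ for the determinant of $\gamma$ on $R_+$. Divide a translation invariant volume form on $w+R_+$ by a right invariant volume form on $\Gamma$. The result is a nowhere vanishing section of $\pi^*\omega_{Y_y}$ on $E$, transforming by the character $\det\gamma/\det\Ad\gamma$. Since $\Pic(Y_y)=\X(\Gamma)$, this character is $\kappa$. Thus
\begin{equation}\label{modulus}
|\kappa(\gamma)|\,|\det\gamma|^{-1}d_r\gamma=d_l\gamma.
\end{equation}
The adelic norm of the section is $e^{\kappa(\bh(x))}$. As in \cite{Sa}, integration along the fibres at each place therefore gives
\begin{equation}\label{fubini}
\int_{E(\A)}f(x)e^{-\kappa(\bh(x))}\,dx=\int_{Y_y^\cF(\A)}\int_{\Gamma(\A)}f(\gamma x)\,d_r\gamma\,d\tau.
\end{equation}
Here $\tau$ is the product of the $\tau_v$ with the normalizing factors of Section~\ref{constant}. By Proposition~\ref{fibre}(3), its convergence factors are inverse to those of $d_r\gamma$. In particular, $\tau$ is a non-zero Radon measure on $Y_y^\cF(\A)$. Its total mass is $\tau(Y_y)\in(0,\infty]$, because $Y_y\setminus Y_y^\cF$ has measure zero at every place.

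Let $\psi\in C_c(Y_y^\cF(\A))$ and $\phi\in C_c(\fa_\Phi)$ be non-negative. For $h=h(u)$ with $u\in\RR^b$, put
$$\Sigma(h)=\sum_{m\in Y_y(F)\setminus Z}\psi(m)\,\phi(\bh(m)-h)\,H(m)^{-a}.$$
For a compact set $\Omega'\subset E(\A)$, let $\Sigma_{\Omega'}(h)$ be the part of this sum with $m\in\pi(E(F)\cap t(u)\Omega')$.

\begin{proposition}\label{local}
As $\min_ku_k\to\infty$, we have
$$\limsup\Sigma_{\Omega'}(h)\leq\int\psi\,d\tau\int\phi\,dh\leq\liminf\Sigma(h).$$
\end{proposition}

\begin{proof}
Write $t=t(u)$, which is central in $G_w(\A)$, and let $\bar\gamma$ be the image of $\gamma$ in $G_w$. For $\Psi\in C_c(E(\A)\times[G_w])$, define
$$\nu_u(\Psi)=\int_{[\Gamma]}\ \sum_{x\in E(F)\text{ ordinary}}\Psi(\gamma^{-1}x,t^{-1}\bar\gamma)\,|\det\gamma|^{-1}\,d_r\gamma.$$
Substituting $\gamma=ntg$ turns this into
$$\int_{[G_w]}\int_{[U]}|\det g|^{-1}|\det t|^{-1}\sum_x\Psi\bigl(g^{-1}(t^{-1}n^{-1}t)\,t^{-1}x,\,g\bigr)\,dn\,dg.$$
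We can take $n$ and $g$ in fixed compact sets. The elements $t^{-1}n^{-1}t$ then stay in a compact set, and they converge to the finite part of $n^{-1}$, which preserves $dx$. All weights of $t$ on $R_+$ tend to infinity. By Proposition~\ref{fibre}(1) and (2), Lemma~\ref{sieve} applies to $E\subset w+R_+$, with origin $w$. It shows that the integrand is bounded and converges pointwise to $\int\Psi(x,g)\,dx$. Hence
\begin{equation}\label{limit}
\nu_u(\Psi)\longrightarrow\iint\Psi\,dx\,dg.
\end{equation}

Choose a non-negative $f\in C_c(E(\A))$ with $\int f(\gamma x)\,d_r\gamma=\psi(\pi(x))$, and choose $\xi\in C_c([G_w])$ with $0\leq\xi\leq1$. We apply \eqref{limit} to
$$\Psi(x,g)=f(x)\,e^{-\kappa(\bh(x))}\,\phi(\bh(x)+\deg g)\,\xi(g).$$
By \eqref{tam} and \eqref{fubini}, the limit is at most $\int\psi\,d\tau\int\phi\,dh$, and it approaches this value as $\xi$ increases to $1$.

The $\Gamma(F)$-orbits of ordinary points in $E(F)$ are free, and they correspond to the points of $Y_y(F)\setminus Z$. Unfolding and using \eqref{modulus}, we find
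$$\nu_u(\Psi)=\sum_{m=\pi(x)}\phi(\bh(m)-h)\,H(m)^{-a}\int_{\Gamma(\A)}f(\gamma^{-1}x)\,\xi(t^{-1}\bar\gamma)\,d_l\gamma.$$
The last integral is at most $\psi(m)$, which gives the second inequality. If $x\in t\Omega'$ and $f(\gamma^{-1}x)\neq0$, then $t^{-1}\gamma$ lies in a fixed compact set, because the action is proper. Taking $\xi=1$ on the image of this set makes the integral equal to $\psi(m)$ for all such $x$. This gives the first inequality.
\end{proof}

\subsection{Summation over the fibres}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $N(B)$ be the counting function. Fix $\eta>0$. For each $y$, choose $\phi$ of integral one, supported where $|\kappa|\leq\eta$. For maximal $\cF$, put
$$\mathcal D_\cF^\pm=\{h(u):\ \min_ku_k\geq\sqrt\beta,\ \kappa(h(u))\leq\beta\pm\eta\}.$$
Since $\kappa$ is positive on $\Phi_\cF\setminus\{0\}$, we have
\begin{equation}\label{volume}
\int_{\mathcal D_\cF^\pm}e^{\kappa(h)}\,dh\sim e^{\pm\eta}\,\frac{e^\beta\beta^{b-1}}{(b-1)!}\int_{\Phi_\cF}e^{-\kappa(h)}\,dh.
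\end{equation}
Note that $e^\beta\beta^{b-1}=a^{b-1}B^a(\log B)^{b-1}$.

For the lower bound, take $0\leq\psi\leq1$ and consider $\int_{\mathcal D_\cF^-}\Sigma(h)e^{\kappa(h)}\,dh$. Each point $m$ contributes at most $e^\eta$. For large $B$, it contributes only if $H(m)\leq B$ and $\bh(m)$ lies in the interior of $\Phi_\cF$. By Corollary~\ref{cover}, no point contributes for two different $\cF$. We sum over all maximal $\cF$ and over finitely many $y$, and we apply Proposition~\ref{local} and \eqref{volume}. Letting $\psi$ increase to $1$, enlarging the finite set of $y$, and letting $\eta\to0$, we obtain
$$\liminf_{B\to\infty}\frac{N(B)}{B^a(\log B)^{b-1}}\geq\sum_yc_y.$$
The sum is non-empty and has positive terms. It is finite by Proposition~\ref{tight}.

For the upper bound, fix $\varepsilon>0$ and consider the points $m$ with a representative $x\in R_\cF(F)\cap t(u)\Omega_\varepsilon$ as in Proposition~\ref{tight}. The component $w'$ of $x$ in $R_0(F)$ is fixed by $t(u)$. It therefore lies in a fixed compact subset of $R_0(\A)$, and so in a finite set independent of $B$. Thus only finitely many fibres $y=\rho(w')$ occur.

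Each such $w'$ is conjugate under $G_0(F)$ to the point $w$ chosen for $y$ and $\cF$. Indeed, both lie in the same geometric orbit by the choice of $S^\flat$, and $H^1(F,G_w)$ is trivial. The finitely many conjugating elements commute with $t(u)$, and $E$ is closed in $R^\st$. So we can assume that $x\in E(F)\cap t(u)\Omega'$ for a compact set $\Omega'\subset E(\A)$ independent of $B$.

It follows that $\bh(m)=h(u)+O(1)$. Every $h$ with $\phi(\bh(m)-h)\neq0$ then has the form $h(u')$ with $u'=u+O(1)$. For large $B$ such an $h$ lies in $\mathcal D_\cF^+$, and $x\in t(u')\Omega''$ for another fixed compact set $\Omega''$. Choose $0\leq\psi\leq1$ equal to $1$ on $\pi(\Omega')$. Then $m$ contributes at least $e^{-\eta}$ to $\int_{\mathcal D_\cF^+}\Sigma_{\Omega''}(h)e^{\kappa(h)}\,dh$. Proposition~\ref{local}, Corollary~\ref{cover} and \eqref{volume} now give
$$\limsup_{B\to\infty}\frac{N(B)}{B^a(\log B)^{b-1}}\leq a^{b-1}\varepsilon+e^{2\eta}\sum_yc_y.$$
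We conclude by letting $\varepsilon$ and $\eta$ tend to zero.
\end{proof}

\section{Point configurations and del Pezzo surfaces}\label{examples}

Let $A$ be an \'etale $F$-algebra of degree $n$, and let $2\leq r\leq n-2$ be prime to $n$. We take $\Lambda_0=F\times A$ and $\Lambda_1=A$, with
$$V=F^r\oplus A,\qquad R=\Hom_F(A,F^r),\qquad G_\bd=\GL_r\times A^\times,\qquad\Theta={\det}^n\cdot N_{A/F}^{-r}.$$
Both assumptions of Section~\ref{fine} follow from the coprimality of $r$ and $n$. The resulting moduli space $M_{r,A}$ is the twist by $A$ of the space $(\mathbb P^{r-1})^n/\!/\mathrm{PGL}_r$ of stable configurations of $n$ ordered points.

A geometric submodule consists of a subset of the $n$ vectors and a subspace containing them. For a general configuration, each non-empty fibre of a map $p_\be$ is thus a Grassmannian. So there are no ambiguous vectors, and $Z$ is the set of rational points of a proper closed subset.

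\begin{corollary}\label{config}
For every adelically metrized big line bundle on $M_{r,A}$, there is a dense open subset $M^\circ$ such that
$$\#\{m\in M^\circ(F):H(m)\leq B\}\sim\Bigl(\sum_{y\in\varphi(M^\circ(F))}c_y\Bigr)B^a(\log B)^{b-1}.$$
\end{corollary}

The split quintic del Pezzo surface is $(\mathbb P^1)^5/\!/\mathrm{PGL}_2$, and its automorphism group is the symmetric group permuting the five points. Every smooth quintic del Pezzo surface over $F$ is therefore of the form $M_{2,A}$ with $A$ of degree five; see \cite{Sk}. This gives the following.

\begin{corollary}
The Batyrev--Manin conjecture holds, with a closed exceptional set and with the constant of Batyrev and Tschinkel, for every big line bundle on every smooth quintic del Pezzo surface over a number field.
\end{corollary}

For example, if the surface has a conic bundle with fibre class $f$, then $-K_M+\alpha f$ has $a=b=1$ for every rational $\alpha>0$. The leading constant is the sum of the Peyre constants of the conics meeting $M^\circ$. In degree five, this extends the range $\alpha>1$ of \cite{FL}.

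Finally, Theorem~\ref{main} also covers many singular moduli spaces. Let $\bd$ be an indivisible dimension vector for an acyclic quiver, and let $\Theta$ be any stability admitting stable representations. A small generic perturbation of $\Theta$ defines a fine moduli space which resolves the singularities of the $\Theta$-semistable moduli space. A big line bundle on the latter pulls back to a big line bundle on this resolution. The theorem thus gives the asymptotic formula for every polarization of the singular space, with $a$, $b$ and the constant computed on the resolution.

\end{document}
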